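\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZZ}{\mathbb{Z}}
\newcommand{\RRR}{\mathbb{R}}
\newcommand{\TTT}{\mathbb{T}}
\newcommand{\LLL}{\mathbb{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\alg}{\mathfrak{A}}
\newcommand{\w}{\omega}
\newcommand{\ee}{\varepsilon}
\newcommand{\case}[2]{\smallskip\noindent\textbf{Case #1:} #2}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1:} \textit{#2}}

\begin{document}

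\title[Generic growth of Sobolev norms on $\TTT^4$]{Generic growth of Sobolev norms for the energy-critical nonlinear Schr\"odinger equation on $\TTT^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we show that unbounded Sobolev orbits are generic for the defocusing cubic nonlinear Schr\"odinger equation on rational four-dimensional tori. There is $s_0>1$ such that, for all but countably many $s\in(1,s_0)$, the data in $H^s$ whose solutions satisfy $\limsup_{t\to\infty}\|u(t)\|_{H^s}=\infty$ form a dense $G_\delta$ set. The same holds on Baire-generic rectangular tori, and for the focusing equation below the ground state threshold. The proof uses Hofer's geometry to attach a growing high-frequency profile to a background solution whose dynamics is unknown.
\end{abstract}

\maketitle

\section{Introduction}

We study the long-time behavior of the cubic nonlinear Schr\"odinger equation (NLS)
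\begin{equation}\label{eq:NLS}
(i\partial_t+\Delta)u=\mu|u|^2u,\qquad u(0)=u_0,
\end{equation}
on a rectangular torus $\TTT^4_\lambda=\RRR^4/\prod_{i=1}^4\lambda_i\ZZZ$, $\lambda\in(0,\infty)^4$. The sign $\mu=+1$ is defocusing and $\mu=-1$ is focusing. We call the torus \emph{rational} if all the ratios $\lambda_i^2/\lambda_j^2$ are rational. The flow preserves the mass and the energy,
\[
M(u)=\int|u|^2\,dx,\qquad E(u)=\frac12\int|\nabla u|^2\,dx+\frac\mu4\int|u|^4\,dx,
\]
and the energy space $H^1$ is critical for the scaling.

\subsection{The defocusing case ($\mu=+1$)}
Yue \cite{Yue} proved that all $H^1$ solutions are global. They stay bounded in $H^1$, and higher regularity persists (Remark \ref{rmk:persistence}). Our main theorem says that for a typical solution the bound fails just above $H^1$.

\begin{thm}[Generic growth for the defocusing NLS]\label{thm:main}
There exist $s_0>1$ and an at most countable set $\mathcal E$ with the following property. Let $s\in(1,s_0)\setminus\mathcal E$ and $\mu=+1$. On every rational torus, the data $u_0$ for which
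\begin{equation}\label{eq:unbounded}
\limsup_{t\to+\infty}\|u(t)\|_{H^s}=\infty
\end{equation}
form a dense $G_\delta$ subset of $H^s(\TTT^4_\lambda)$. For each such $s$, the same holds for a residual set of $\lambda\in(0,\infty)^4$.
\end{thm}

There is no restriction on the size or the symmetry of the data. Let us call a datum $p$ \emph{trapped in $H^s$} if there are $\delta,K>0$ such that every solution with $\|u_0-p\|_{H^s}\le\delta$ exists and satisfies $\|u(t)\|_{H^s}\le K$ for all $t\ge0$. Theorem \ref{thm:main} is a consequence of the following statement about individual data.

\begin{thm}[Instability near every datum]\label{thm:two}
Let the torus be rational, $\mu=\pm1$ and $1<s<\sigma<s_0$. Then no $p\in H^\sigma$ is trapped both in $H^s$ and in $H^\sigma$. In particular, a smooth datum is trapped in $H^s$ for at most one $s\in(1,s_0)$.
\end{thm}

The number $s_0$ produced by the proof is very close to $1$. We do not show that $\mathcal E$ is empty, and we obtain no rate in \eqref{eq:unbounded}.

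On $\RRR^4$, Ryckman-Vi\c{s}an \cite{RV} proved global well-posedness together with scattering, and the higher Sobolev norms stay bounded. On tori, the energy-critical theory rests on the Strichartz estimates of Bourgain \cite{B93}, Bourgain-Demeter \cite{BD} and Killip-Vi\c{s}an \cite{KV}, and on the critical multilinear estimates of Herr-Tataru-Tzvetkov \cite{HTT3,HTT4}. Large solutions are global by Ionescu-Pausader \cite{IP} on $\TTT^3$, Yue \cite{Yue} on $\TTT^4$ and Kwak \cite{Kwak} in higher dimensions. These theorems leave open what takes the place of scattering. For upper bounds on Sobolev norms at small energy on irrational tori, see Deng \cite{Deng} and Zhu \cite{Zhu}.

Bourgain \cite{B00} asked whether the periodic NLS has solutions satisfying \eqref{eq:unbounded} for some $s>1$. Colliander-Keel-Staffilani-Takaoka-Tao \cite{CKSTT} showed that $0$ is not trapped in $H^s(\TTT^2)$, and Guardia-Kaloshin \cite{GK} estimated the time of growth. Hani-Pausader-Tzvetkov-Visciglia \cite{HPTV} found unbounded orbits on $\RRR\times\TTT^d$. Very recently Chen \cite{Chen} answered Bourgain's question on the square $\TTT^2$: for each $s>1$ there is a solution whose $H^s$ norm tends to infinity. These solutions are built around carefully tuned solutions of the integrable one-dimensional equation.

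Unbounded orbits are expected to be abundant as well. Hani \cite{Hani} observed that their genericity follows from Baire's theorem if a dense set of data is not trapped, a property which he called long-time strong instability. Such instability has been proved near special solutions: plane waves \cite{Hani,Chen} and, for $0<s<1$, finite gap tori \cite{GHHMP}. Generic growth is known for the integrable cubic Szeg\H{o} equation by G\'erard-Grellier \cite{GG}. To our knowledge, Theorem \ref{thm:main} is the first genericity result above the energy space for NLS on a torus.

We now describe the proof of Theorem \ref{thm:two}. Suppose that $p$ is trapped in both spaces. We add to $p$ a profile $w$ of small $H^s$ norm, concentrated at scale $N^{-1}$. On a rational torus this profile refocuses periodically, and on the time scale $T_*\sim N^{2(s-1)}$ it follows the continuous resonant equation of Faou-Germain-Hani \cite{FGH} and Buckmaster-Germain-Hani-Shatah \cite{BGHS}. We embed the cascade of \cite{CKSTT} in that equation, so that the profile alone becomes large in $H^s$. Because \eqref{eq:NLS} is energy-critical, $T_*$ is a small power of $N$.

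The difficulty lies in the background. Its coupling to the profile is polynomially small, but errors may be amplified by $e^{CT_*}$. The perturbed background could then send energy up to frequency $N$ and destroy the profile. Trapping in $H^\sigma$ excludes this for unperturbed backgrounds only, since $w$ is large in $H^\sigma$. So we do not compare individual trajectories. We regard the whole family ``unperturbed background plus profile'' as the flow of a second Hamiltonian, which is close to that of \eqref{eq:NLS} in Hofer's metric \cite{Hofer}. This metric is invariant under conjugation and therefore does not see the factor $e^{CT_*}$. A fixed point argument based on the action selectors of Viterbo \cite{Vit} and Hofer-Zehnder \cite{HZ} gives a trajectory of each system with nearby initial values and the same final value.

These initial values are close to the intended ones only in $L^2$, and an $H^s$ ball has zero symplectic capacity. To recover regularity we use the resonant clusters of Bourgain \cite{B99}. Up to small errors, the background rotates each high-frequency cluster by a unitary matrix which depends only on the shape of the cluster. We put a few reference modes of every shape into the datum. At the fixed point the reference modes return to their initial position. Hence all the rotations are close to the identity, and this forces the fixed point to be regular.

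Symplectic rigidity was brought to Hamiltonian PDE by Kuksin \cite{Kuk} in the form of non-squeezing. In finite dimensions, Entov-Polterovich \cite{EP} used it to obtain instabilities that survive $C^0$-small perturbations of the Hamiltonian.

\subsection{The focusing case ($\mu=-1$)}
Here solutions may blow up. Let $W(x)=(1+|x|^2/8)^{-1}$ be the Euclidean ground state. By \cite[Corollary 1.3]{Yue}, the solution is global if
\begin{equation}\label{eq:threshold}
\|\nabla u_0\|_{L^2}^2+c_*M(u_0)<\|\nabla W\|^2_{L^2(\RRR^4)},\qquad E(u_0)+\frac{c_*}2M(u_0)<\frac14\|\nabla W\|^2_{L^2(\RRR^4)},
\end{equation}
where $c_*$ is the coefficient of the $L^2$ term in the sharp Sobolev inequality on the torus.

\begin{thm}[Generic growth for the focusing NLS]\label{thm:focusing}
Let $\mu=-1$, and let $s$ and the torus be as in Theorem \ref{thm:main}. For a dense $G_\delta$ set of data in $H^s$, the $H^s$ norm is unbounded on the maximal forward interval of existence. In particular, a generic datum in the open set \eqref{eq:threshold} gives a global solution satisfying \eqref{eq:unbounded}.
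\end{thm}

\subsection{Outline of the paper}
Section 2 contains the fixed point lemma. Section 3 sets up the function spaces and the local theory. Section 4 treats the resonant clusters and the reference modes. In Section 5 we construct the growing profile. In Section 6 we turn the flow into globally controlled symplectic maps, assuming one lemma on high frequencies. The main theorems are proved in Section 7, and that lemma in Section 8.

\section{A fixed point lemma}

On a complex Hilbert space, gradients are taken with respect to $\operatorname{Re}\langle\cdot,\cdot\rangle$, and the vector field of a Hamiltonian $H$ is $-i\nabla H$. We say that a diffeomorphism of $\mathbb C^m$ has \emph{size at most $h$} if it is the time-one map of a smooth Hamiltonian with complete flow and $\int_0^1\sup|H(t,\cdot)|\,dt\le h$. The size is subadditive under composition. It is unchanged by inversion and by conjugation with any symplectic diffeomorphism.

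\begin{lem}\label{lem:fixed}
If $\psi$ has size at most $h<\rho^2/16$, then $\psi(\xi)=e^{-i\vartheta}\xi$ for some $\vartheta\in[1,2]$ and some $\xi$ with $|\xi|\le\rho$.
\end{lem}

\begin{proof}
Cutting off the Hamiltonian $H$ of $\psi$ away from the trajectories that start in $\{|\xi|\le\rho\}$, we may assume that it has compact support. Write $F\#H$ for the Hamiltonian of the composition of the flow of $F$ with that of $H$. There is a $C^0$-continuous function $\mathbf c$ on compactly supported Hamiltonians with the following properties (\cite{Vit,HZ}; see \cite[Sections 1.1 and 2.1]{FGS}).
\begin{enumerate}
\item $\mathbf c(F)$ belongs to the set of actions of the one-periodic orbits of $F$. This set has measure zero and depends only on the time-one map.
\item $|\mathbf c(F\#H)-\mathbf c(F)|\le\int_0^1\sup|H(t,\cdot)|\,dt$.
\item $\mathbf c(F)=\max F$ if $F\ge0$ is autonomous, equals $\max F$ on an open set, has only the critical values $0$ and $\max F$, and has no nonconstant orbit of period at most $1$.
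\end{enumerate}
Choose smooth compactly supported functions $\phi_0,\phi_1$ on $[0,\infty)$ with derivatives in $[-\frac12,0]$, such that $\phi_0'=-\frac12$ on $[0,\rho^2/2]$, $\operatorname{supp}\phi_1\subset[0,\rho^2/2)$ and $\phi_1(0)=\rho^2/8$. Put $F_\beta(\xi)=(\phi_0+\beta\phi_1)(|\xi|^2)$ for $0\le\beta\le1$. The time-one map of $F_\beta$ multiplies $\xi$ by $e^{i\vartheta}$, where $\vartheta\in[0,2]$ everywhere and $\vartheta\in[1,2]$ on the ball $B=\{|\xi|^2\le\rho^2/2\}$. By (3) and uniform approximation, $\mathbf c(F_\beta)=\phi_0(0)+\beta\rho^2/8$.

Suppose that the conclusion fails. Then for every $\beta$ the time-one map of $F_\beta\#H$ has no fixed point in $B$. The flow of $F_\beta$ preserves the complement of $B$, and there $F_\beta=F_0$. So the fixed points and their actions, computed by following first $H$ and then $F_\beta$, do not depend on $\beta$. By (1) and continuity, $\mathbf c(F_\beta\#H)$ is constant. Now (2) gives $\rho^2/8\le2h$, a contradiction.
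\end{proof}

\section{Adapted function spaces and local theory}

From now on the torus is rational, unless we say otherwise. After a dilation, its frequency lattice $\LLL\subset\RRR^4$ satisfies $n\cdot k\in\ZZZ$ for all $n,k\in\LLL$, so that $e^{it\Delta}$ has period $2\pi$. We use the normalized measure on the torus, and we write $\Pi_Z$ for the Fourier projection to a set $Z\subset\LLL$.

The function $f(t)=e^{2i\mu t\|u\|_2^2}e^{-it\Delta}u(t)$ has the same Sobolev norms as $u(t)$. It solves $i\partial_tf=\NN_t(f)$, where $\NN_t(f)=\NN_t(f,f,f)$ and, with $u_j=e^{it\Delta}f_j$,
\[
\NN_t(f_1,f_2,f_3)=\mu e^{-it\Delta}\big(u_1\bar u_2u_3-\langle u_1,u_2\rangle u_3-\langle u_3,u_2\rangle u_1\big).
\]
This equation has the Hamiltonian $h_t(f)=\frac14\langle\NN_t(f),f\rangle$.

\begin{definition}
Let $I$ be an interval with $|I|\le2\pi$. For a right-continuous scalar function on $I$, the $V^2$ norm is the sum of the supremum norm and the $2$-variation. Set
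\[
\|f\|_Y^2=\sum_{n\in\LLL}\|\hat f(\cdot,n)\|_{V^2}^2,\qquad \|F\|_{Y'}=\sup_{\|g\|_Y\le1}\Big|\int_I\langle F,g\rangle\,dt\Big|.
\]
\end{definition}

Thus $e^{it\Delta}Y$ is the space $Y^0$ of \cite{HTT3}. Testing against step functions gives $\|\int_{t_0}^tF\|_Y\lesssim\|F\|_{Y'}$. Note that $\|\cdot\|_Y^2$ is additive over disjoint sets of frequencies.

Fix a partition of $\LLL$ into \emph{blocks} $B_R$, $R=1,2,4,\dots$, with $R\le\langle n\rangle<4R$ on $B_R$, and let $P_R=\Pi_{B_R}$. The constants in this section do not depend on the partition. An \emph{envelope} is a positive sequence $\w$ with $\w_R/64\le\w_{2R}\le\w_R$. We put
\[
\|f\|_\w=\sup_R\w_R^{-1}\|P_Rf\|_2,\qquad\|f\|_{Y,\w}=\sup_R\w_R^{-1}\|P_Rf\|_Y,
\]
and similarly for $Y'$. The subscript $(r)$ stands for the envelope $\w_R=R^{-r}$. In particular $\|f\|_{(r)}\le\|f\|_{H^r}$.

We use two known estimates, both recorded in \cite[Sections 3 and 4]{Yue}. If $f$ has frequencies in a cube of side $R$, then \cite{BD,KV}
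\begin{equation}\label{eq:strichartz}
\|e^{it\Delta}f\|_{L^q(I\times\TTT^4)}\lesssim_qR^{2-6/q}\|f\|_Y,\qquad 3<q\le\infty.
\end{equation}
Consequently the $L^3$ norm is $O(R^{1/100}\|f\|_Y)$. For $R'\le R$, the strip decomposition of \cite[Proposition 2.8]{HTT4} gives an absolute $\kappa_0>0$ with
\begin{equation}\label{eq:bilinear}
\|e^{it\Delta}P_Rf\cdot e^{it\Delta}P_{R'}g\|_{L^2(I\times\TTT^4)}\lesssim R'\Big(\frac{R'}R+\frac1{R'}\Big)^{\kappa_0}\|f\|_Y\|g\|_Y.
\end{equation}

\begin{lem}\label{lem:quad}
Let $\kappa=\min(1/14,\kappa_0/2)$. Suppose that each of $f_1,\dots,f_4$ is supported in one block, and let $R_1\ge R_2\ge R_3\ge R_4$ be the sizes of these blocks in decreasing order. The integral below vanishes unless $R_1\sim R_2$, and
\begin{equation}\label{eq:quad}
\Big|\int_I\langle\NN_t(f_1,f_2,f_3),f_4\rangle\,dt\Big|\lesssim R_3R_4\Big(\frac{R_4}{R_3}\Big)^\kappa\Big(\frac{R_3}{R_1}+\frac1{R_3}\Big)^\kappa\prod_j\|f_j\|_Y.
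\end{equation}
It is also $O(|I|R_3^2R_4^2\prod_j\|f_j\|_Y)$.
\end{lem}

\begin{proof}
The two subtracted terms in $\NN_t$ contribute $O(|I|\prod\|f_j\|_Y)$. For the main term, two applications of \eqref{eq:bilinear} give the factor $R_3R_4(R_3/R_1+1/R_3)^{\kappa_0}$. Alternatively, split the two highest functions into cubes of side $R_3$. Each cube interacts with boundedly many others. Using \eqref{eq:strichartz} with $q=7/2$ for the three highest functions and $q=7$ for the lowest gives the factor $R_3^{6/7}R_4^{8/7}$. The geometric mean of the two bounds yields \eqref{eq:quad}. The last claim follows by placing the two lowest functions in $L^\infty$.
\end{proof}

\begin{prop}[Nonlinear estimates]\label{prop:nonlinear}
Let $F=\NN_t(f_1,f_2,f_3)$. The following bounds are uniform in the envelope $\w$.
\begin{enumerate}
\item $\|F\|_{Y',\w}\lesssim\sum_i\|f_i\|_{Y,\w}\prod_{j\ne i}\|f_j\|_{Y,(1)}$. If $\w\equiv1$, any one of the three terms suffices.
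\item If the norms $(1)$ in part (1) are replaced by $(s)$ with $1<s<2$, the implicit constant tends to $0$ with $|I|$.
\item Let $1\le r\le1+\kappa/4$ and $R>L$. If two of the $f_i$ are supported in blocks larger than $L$, then
\[
\|P_RF\|_{Y'}\lesssim(R^{2-2r}+L^{-\kappa})\,\w_R\sum_i\|f_i\|_{Y,\w}\prod_{j\ne i}\|f_j\|_{Y,(r)}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let the output lie in $B_R$ and the inputs in blocks $R'\ge R''\ge R'''$. Then $R'\gtrsim R$, so $\w_{R'}\lesssim\w_R$. Measure the highest input with $\w$ and the other two with $(r)$. By \eqref{eq:quad}, the resulting coefficient is at most a constant times $\w_R(R''R''')^{1-r}$ times
\[
\begin{cases}
(R'''/R'')^\kappa(R''/R+1/R'')^\kappa,&\text{if }R\ge R''\text{, in which case }R'\sim R,\\
(R/R'')\min(R/R''',R'''/R)^\kappa,&\text{if }R<R''\text{, in which case }R'\sim R''.
\end{cases}
\]
Summing over all blocks with $r=1$ gives (1), and summing over $R''>L$ gives (3). If $\w\equiv1$, assigning the norm $\w$ to a lower input only improves the coefficient. For (2), the terms with $R''>L$ gain a factor $L^{1-s}$, and those with $R''\le L$ have total coefficient $O(|I|L^C\w_R)$ by the last claim of Lemma \ref{lem:quad}.
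\end{proof}

\begin{prop}[Local theory]\label{prop:lwp}
Let $1<s<2$ and $K'>0$. There is $\tau>0$ with the following property. Consider a Hamiltonian $\sum_{i=1}^3c_i(\beta)\,h_t\circ\Pi_{Z_i}$, where $\beta$ is a parameter and $|c_i|,|c_i'|\le1$. If $t_0\in I$, $|I|\le\tau$ and $\|f_0\|_{(s)}\le K'$, then the solution with $f(t_0)=f_0$ exists on $I$, and for every envelope
\[
\|f\|_{Y,\w}+\|\partial_\beta f\|_{Y,\w}\le2\|f_0\|_\w.
\]
\end{prop}

\begin{proof}
By Proposition \ref{prop:nonlinear}(2), the Duhamel map is a contraction on $\{\|f\|_{Y,(s)}\le2K'\}$ and preserves the bound $\|f\|_{Y,\w}\le\frac32\|f_0\|_\w$. Apply the same estimate to the equation for $\partial_\beta f$, first with the envelope $R^{-s}$ and then with $\w$.
\end{proof}

\begin{remark}[Persistence of regularity]\label{rmk:persistence}
This section applies to every rectangular torus. Recall that for $s>1$ the equation is locally well-posed in $H^s$, with an existence time depending only on the norm. Let $u_0\in H^s$, $1<s<2$, and let $u$ be one of the global solutions of \cite{Yue}. Then $u\in X^1\subset Y^1$ on bounded intervals, so $R\|P_Rf\|_Y\to0$. Choose an envelope with $\|u_0\|_\w\le1$ and $\sum R^{2s}\w_R^2<\infty$, and set $\w'_R=\w_R+\delta/R$. The proof of Proposition \ref{prop:nonlinear} gives
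\[
\|f\|_{Y,\w'}\le\|f(t_0)\|_{\w'}+C\big(|I|L^C\|f\|_{Y,(1)}+\|P_{>L}f\|_{Y,(1)}\big)\|f\|_{Y,(1)}\|f\|_{Y,\w'}.
\]
Take $L$ large and $I$ short, absorb the last term, iterate, and let $\delta\to0$. This shows that $u\in C(\RRR;H^s)$.
\end{remark}

\section{Resonant clusters}

Two points $n,n'\in\LLL$ are \emph{$\ell$-linked} if $|n-n'|\le\ell$ and $\big||n|^2-|n'|^2\big|\le\ell$. The connected components of this graph are the \emph{$\ell$-clusters}. The next lemma is a version of the separation lemma in \cite{B99}.

\begin{lem}\label{lem:cluster}
There is an absolute constant $D\ge10$ such that the following holds for large $\ell$. Every $\ell$-cluster $\CC$ has cardinality and diameter at most $\ell^D$. If $\pi_V$ is the orthogonal projection to $V=\operatorname{span}(\CC-\CC)$, then $|\pi_Vn|\le\ell^D$ on $\CC$.
\end{lem}

\begin{proof}
Let $L_j$ be the largest number of points in a chain of distinct, consecutively linked points whose steps span a space of dimension at most $j$. Then $L_0=1$. Take such a chain with more than $L_{j-1}$ points, and let $V$ be the span of its steps. Each point $n$ of the chain lies in a subchain of $L_{j-1}+1$ points, whose steps must span $V$. For $n'$ in this subchain, $k=n'-n$ satisfies $|k|\le\ell L_{j-1}$ and
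\[
2|n\cdot k|=\big||n'|^2-|n|^2-|k|^2\big|\le2(\ell L_{j-1})^2.
\]
These vectors $k$ contain a basis of $V$, whose Gram matrix is integral. Cramer's rule gives $|\pi_Vn|\le(\ell L_{j-1})^C$. All points of the chain have the same component in $V^\perp$, so they lie in a ball of this radius. Hence $L_j\le(\ell L_{j-1})^{C'}$, and $L_4$ is at most a fixed power of $\ell$. This bounds the diameter and the cardinality. The same use of Cramer's rule then bounds $\pi_Vn$ on the whole cluster.
\end{proof}

Let $N$ be a large parameter; $o(1)$ will refer to $N\to\infty$. Define
\begin{equation}\label{eq:ell}
\nu=\frac\kappa{10},\qquad\ell=N^{1/(400D)},\qquad\ell_0=\ell^{\nu/(8D)},\qquad N^{20(s_0-1)}=\ell_0^\nu.
\end{equation}
The last relation defines the absolute constant $s_0$, and $0<s_0-1<\kappa/1000$.

We now choose the blocks. Let $\langle n\rangle_*$ be the minimum of $\langle\cdot\rangle$ on the $\ell$-cluster of $n$ if this minimum exceeds $N^{1/5}$, and let $\langle n\rangle_*=\langle n\rangle$ otherwise. Put $B_R=\{R\le\langle n\rangle_*<2R\}$. Each block with $R>N^{1/3}$ is then a union of $\ell$-clusters, and hence of $\ell_0$-clusters. Let $\HH\subset L^2$ be the span of these blocks.

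Two clusters $\CC,\CC'$ have the \emph{same shape} if $\CC'=\CC+m$ with $m\perp\CC-\CC$. Such a translation preserves all the differences $n-n'$ and $|n|^2-|n'|^2$ in the cluster. For $\ell'\in\{\ell,\ell_0\}$, let $\alg_{\ell'}$ be the algebra of operators on $\HH$ which are block diagonal with respect to the $\ell'$-clusters and have the same matrix on clusters of the same shape.

\begin{lem}[Reference modes]\label{lem:reference}
There are a union $S\subset\{|n|\sim N^{1/2}\}$ of $\ell$-clusters with $\#S\le N^{1/50}$, and a function $\gamma_0=\Pi_S\gamma_0$ with $\|\gamma_0\|_2\le\ell_0^{3D}$, such that in operator norm
\begin{equation}\label{eq:reference}
\|A\|\le2\|A-A^0\|+\|A\gamma_0\|_2\qquad\text{for all }A\in\alg_\ell,\ A^0\in\alg_{\ell_0}.
\end{equation}
\end{lem}

\begin{proof}
Let $\CC$ be an $\ell_0$-cluster occurring in $\HH$, let $n\in\CC$, and let $V=\operatorname{span}(\CC-\CC)$. Since $|\pi_Vn|\le\ell_0^D<|n|$, we have $\dim V\le3$. The space $V$ has a basis of lattice vectors $k_i$ of length at most $\ell_0$. Translations by $\LLL\cap V^\perp$ preserve the links parallel to $V$, and $\CC$ is the component of $n$ for these links. So the $k_i$ and the integers $n\cdot k_i=O(\ell_0^{D+1})$ determine the shape of $\CC$. Choose one cluster of each shape. There are at most $\ell_0^{6D}$ pairs $(\CC,n)$ with $\CC$ chosen and $n\in\CC$.

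Fix a chosen $\CC$. The Gram determinant $g$ of the $k_i$ is an integer in $[1,\ell_0^6]$, and $g\pi_{V^\perp}$ maps $\LLL$ into $\LLL\cap V^\perp$. Hence $\LLL\cap V^\perp$ is $O(\ell_0^6)$-dense in $V^\perp$, and $|\pi_{V^\perp}k|\ge\ell_0^{-6}$ for $k\in\LLL\setminus V$. Removing $O(\ell^4)$ thin bands from the unit sphere of $V^\perp$, we find a unit vector $e\in V^\perp$ with
\[
|e\cdot k|\gtrsim\ell^{-10}\qquad\text{for all }k\in\LLL\setminus V,\ |k|\le\ell.
\]
For each $y\in[N^{1/2},2N^{1/2}]$ there is $m\in\LLL\cap V^\perp$ such that $\CC+m$ lies within $O(\ell_0^D)$ of $ye$. Since $N^{1/2}\ell^{-10}\gg\ell^{D+1}$, every $\ell$-link within distance $O(\ell^D)$ of $ye$ is parallel to $V$. It follows that $\CC+m$ is an $\ell_0$-cluster. The $\ell$-cluster containing it is $\CC^++m$, where $\CC^+$ is the component of $\CC$ for the $\ell$-links parallel to $V$. The shapes of these two clusters do not depend on $y$.

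Assign to the pairs $(\CC,n)$ values of $y$ separated by $N^{1/4}$, with corresponding translations $m(\CC,n)$. The $\ell$-clusters $\CC^++m(\CC,n)$ are then distinct. Let $S$ be their union, so that $\#S\le\ell^{7D}\le N^{1/50}$. With $\mathbf e_n=e^{in\cdot x}$, put $\gamma_0=\sum_{(\CC,n)}\mathbf e_{n+m(\CC,n)}$.

Let $m$ be one of the translations attached to $\CC$. As $A\in\alg_\ell$,
\[
\|A\Pi_{\CC+m}\|^2\le\sum_{n\in\CC}\|A\mathbf e_{n+m}\|_2^2=\sum_{n\in\CC}\|A\mathbf e_{n+m(\CC,n)}\|_2^2\le\|A\gamma_0\|_2^2.
\]
So $\|A^0\Pi_{\CC+m}\|\le\|A-A^0\|+\|A\gamma_0\|_2$. Every shape is represented, so the same bound holds for $\|A^0\|$. This implies \eqref{eq:reference}.
\end{proof}

Let $q(t)$ be supported in blocks $R\le N^{1/4}$, and let $\ell'\in\{\ell,\ell_0\}$. Define an operator on $\HH$ by summing over the $\ell'$-clusters:
\begin{equation}\label{eq:V}
\VV^{\ell'}_tf=2\sum_\CC\Pi_\CC\NN_t(q,q,\Pi_\CC f).
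\end{equation}
Its entry at $n\ne n'\in\CC$ is $2\mu e^{it(|n|^2-|n'|^2)}$ times the Fourier coefficient of $|e^{it\Delta}q|^2$ at $n-n'$, and its diagonal entries vanish. Thus $\VV_t^{\ell'}$ is a Hermitian element of $\alg_{\ell'}$, and it is zero on one-point clusters. Applying Proposition \ref{prop:nonlinear}(2) on each cluster and summing by Cauchy-Schwarz, we get
\begin{equation}\label{eq:Vsmall}
\|\VV^{\ell'}f\|_{Y'}\le c(|I|)\|q\|^2_{Y,(s)}\|f\|_Y,\qquad c(|I|)\to0\text{ as }|I|\to0.
\end{equation}

\begin{lem}\label{lem:leak}
If $f$ is supported in one block of $\HH$ and $R>N^{1/3}$, then
\[
\big\|P_R\big(2\NN_t(q,q,f)+\NN_t(q,f,q)-\VV_t^{\ell'}f\big)\big\|_{Y'}\lesssim(\ell')^{-\nu}\|q\|_{Y,(1)}^2\|f\|_Y.
\]
Consequently $\|(\VV^\ell-\VV^{\ell_0})f\|_{Y'}\lesssim\ell_0^{-\nu}\|q\|^2_{Y,(1)}\|f\|_Y$ for all $\HH$-valued $f$.
\end{lem}

\begin{proof}
Normalize $q$ and $f$, test against $g=P_Rg$ with $\|g\|_Y\le1$, and put $L=(\ell')^{1/10}$. Split both copies of $q$ into blocks. If one of these blocks is larger than $L$, apply \eqref{eq:quad} to each of the three terms, cluster by cluster for the last one. The total is at most a constant times
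\[
\sum_{L<R_3\le N^{1/4}}(R_3N^{-1/3}+R_3^{-1})^\kappa\lesssim(\ell')^{-\nu}.
\]
It remains to treat $P_{\le L}q$. Expand in Fourier modes, and let $n',n$ be the frequencies of $f,g$. In $2\NN_t(q,q,f)-\VV^{\ell'}_tf$, only pairs $n,n'$ in different clusters survive. As $|n-n'|\lesssim L$, they satisfy $\big||n|^2-|n'|^2\big|>\ell'$. In $\NN_t(q,f,q)$ the time frequency has modulus $|n|^2+|n'|^2+O(L^2)$. So each term has the form $\int_Ie^{i\phi t}\alpha(t)\,dt$, where $|\phi|\ge\ell'/2$ and $\alpha$ is a product of four Fourier coefficients.

Extend $\alpha$ by zero. We have $\|\alpha(\cdot+y)-\alpha\|_{L^2}\lesssim|y|^{1/2}\|\alpha\|_{V^2}$, and the choice $y=\pi/\phi$ shows that the integral is $O(|\phi|^{-1/2}\|\alpha\|_{V^2})$. The space $V^2$ is an algebra, and $\sum_{|k|\lesssim L}\|\hat q(\cdot,k)\|_{V^2}\lesssim L$. By Cauchy-Schwarz in $n$, the sum of all the terms is $O((\ell')^{-1/2}L^2)$, which is acceptable.
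\end{proof}

\section{Euclidean profiles}

Fix $1<s<\sigma<s_0$, and set
\[
\ee=s-1,\quad d=\sigma-s,\quad\eta=\frac{100d}\kappa\le\frac1{10},
\]
\[
N_0=N^{1-\eta},\qquad N_1=N^{1-\eta/2},\qquad N_2=N\log N,\qquad N_3=N^{1+d}.
\]
Since $\eta(\sigma-1)<d$, we have
\begin{equation}\label{eq:front}
N_0^{1-\sigma}=o(N^{-\ee}).
\end{equation}
We shall use the two envelopes
\[
a_R=R^{-s}\min\big(1,(N_2/R)^4\big),\qquad b_R=\min\big(a_R,\max(N^{-s},N_0^4R^{-s-4})\big).
\]
Thus $b\le a$, with equality for $R\le N_0$ and for $R\ge N$. Also $b_R\le N^{-s}$ for $R\ge N_1$. The radius in Lemma \ref{lem:fixed} will be $\rho=N_3^{-s}(N_2/N_3)^4$. It satisfies
\begin{equation}\label{eq:rho}
\rho\ge N^{-s-6d},\qquad\rho N_3^\sigma=o(1),\qquad\rho\le b_R\quad(R\le N_3).
\end{equation}

Let $\Omega$ be the set of points in the blocks $N_1<R\le N_3$ which form one-point $\ell$-clusters. Any other point $n$ of these blocks satisfies $\big|2n\cdot k+|k|^2\big|\le\ell$ for some $0<|k|\le\ell$. Hence
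\begin{equation}\label{eq:thin}
\#\Big(\bigcup_{N_1<R\le N_3}B_R\setminus\Omega\Big)\lesssim\ell^5N_3^3\le N^{3.1}.
\end{equation}
Let $\Psi_t$ be the flow from time $0$ to time $t$ of $i\partial_tf=\Pi_\Omega\NN_t(f)$ on $\Pi_\Omega L^2$. This is a finite-dimensional Hamiltonian system which conserves mass, so $\Psi_t$ is a symplectic diffeomorphism.

\begin{lem}[Stability]\label{lem:stability}
Let $0\le t\le LN^{2\ee}$. On data with $H^1$ norm at most $LN^{-\ee}$, and for large $N$, the maps $\Psi_t^{\pm1}$ increase the $H^1$ norm and every norm $\|\cdot\|_\w$ by at most a factor $C(L)$. They are $C(L)$-Lipschitz there for $\|\cdot\|_{(0)}$ and for $\|\cdot\|_{(1)}$.
\end{lem}

\begin{proof}
The mass and $\frac12\|\nabla f\|_2^2+h_t(f)$ are conserved, and $|h_t(f)|\lesssim\|f\|_{H^1}^4$. So the $H^1$ norm stays comparable to its initial value. By Proposition \ref{prop:nonlinear}(1), each of the other norms and distances grows by at most a factor $1+O(L^2N^{-2\ee})$ on an interval of length $2\pi$.
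\end{proof}

The limit of this flow at frequency $N$ is the continuous resonant equation \cite{FGH,BGHS}
\begin{equation}\label{eq:CR}
i\partial_tg=\mu\RR(g),\qquad\RR(g_1,g_2,g_3)=\int_\RRR e^{-it\Delta}\big(e^{it\Delta}g_1\,\overline{e^{it\Delta}g_2}\,e^{it\Delta}g_3\big)\,dt
\end{equation}
on $\RRR^4$, where $\RR(g)=\RR(g,g,g)$. The Euclidean Strichartz estimates in $L^4_tL^{8/3}_x$ and $L^4_tL^8_x$ give
\begin{equation}\label{eq:CRbound}
\|\RR(g_1,g_2,g_3)\|_2\lesssim\|g_i\|_2\prod_{j\ne i}\|\nabla g_j\|_2,\qquad i=1,2,3.
\end{equation}
So \eqref{eq:CR} is an ordinary differential equation in $H^1$ and in $H^2$. Its Hamiltonian is invariant under phase rotations and under $e^{it\Delta}$, so the $H^1$ norm is conserved and the flow is global.

\begin{lem}\label{lem:CR}
For all $\delta,K>0$ there are $t_*>0$ and a solution of \eqref{eq:CR} with $\hat g(0)\in C_c^\infty$, $\|g(0)\|_{\dot H^s}<\delta$ and $\|g(t_*)\|_{\dot H^s}>K$.
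\end{lem}

\begin{proof}
By complex conjugation we may take $\mu=1$. By the symmetry $g\mapsto cg(c^2t)$ and continuity of the flow in $H^2$, it suffices to find Schwartz data for which the $\dot H^s$ norm grows by an arbitrarily large factor. We start from the resonant system on $\ZZZ^2$,
\[
i\dot y_n=\sum_{\substack{n_1-n_2+n_3=n\\|n_1|^2-|n_2|^2+|n_3|^2=|n|^2}}y_{n_1}\bar y_{n_2}y_{n_3}.
\]
Up to a gauge and a conjugation, this is the system studied in \cite[Section 2]{CKSTT}. It is proved there that it has solutions supported in a fixed finite set for which
\begin{equation}\label{eq:CKSTT}
\sum|n|^{2s}|y_n(t_1)|^2\Big/\sum|n|^{2s}|y_n(0)|^2
\end{equation}
is as large as we like at some time $t_1>0$. Fix such a solution.

Write $x=(x',x'')\in\RRR^2\times\RRR^2$, and let $\|g\|_{\mathcal W}=\int\|\mathcal F_{x'}g(\xi',\cdot)\|_{L^2(\RRR^2)}\,d\xi'$. After a Fourier transform in $x'$, the operator $\RR$ is a convolution over $\xi_1'-\xi_2'+\xi_3'=\xi'$ of the two-dimensional operators
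\[
\RR_\phi(G_1,G_2,G_3)=\int_\RRR e^{-it\phi}e^{-it\Delta}\big(e^{it\Delta}G_1\,\overline{e^{it\Delta}G_2}\,e^{it\Delta}G_3\big)\,dt,
\]
where $\phi=|\xi_1'|^2-|\xi_2'|^2+|\xi_3'|^2-|\xi'|^2$. By the $L^4$ Strichartz estimate on $\RRR^2$, these are bounded on $L^2(\RRR^2)$ uniformly in $\phi$. Hence $\RR$ is a bounded trilinear map on $\mathcal W$.

Let $G=e^{-|x''|^2/2}$. It maximizes the $L^4$ Strichartz inequality \cite{Fos}, and the Euler-Lagrange equation reads $\RR_0(G,G,G)=c_0G$ with $c_0>0$; see also \cite{FGH}. The integrand in $\RR_\phi(G,G,G)$ has $L^2$ norm $O(\langle t\rangle^{-2})$. So $\RR_\phi(G,G,G)$ is continuous in $\phi$ and tends to $0$ as $|\phi|\to\infty$.

Fix a real $\chi\in C_c^\infty(\RRR^2)$ equal to $1$ on the unit disc. For large $Q$ put
\[
g_Q(t,x)=\sum_n\alpha_n(t,x'/Q^2)\,e^{iQn\cdot x'}G(x''),\qquad\alpha_n(t,X)=\chi(X)\,y_n\big(c_0\chi(X)^2t\big).
\]
These functions are bounded in $\mathcal W$, uniformly in $Q$ and in $0\le t\le t_*:=t_1/c_0$. For $\xi_j'=Qn_j+\zeta_j/Q^2$ with fixed $\zeta_j$, we have
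\[
\phi=Q^2\big(|n_1|^2-|n_2|^2+|n_3|^2-|n_1-n_2+n_3|^2\big)+O(Q^{-1}).
\]
Thus $\phi\to0$ for resonant triples and $|\phi|\to\infty$ for the others. By dominated convergence, $i\partial_tg_Q-\RR(g_Q)\to0$ in $L^1([0,t_*];\mathcal W)$ as $Q\to\infty$. By Gronwall's inequality, the solution $g$ with $g(0)=g_Q(0)$ satisfies $\|g(t_*)-g_Q(t_*)\|_{\mathcal W}\to0$.

The norm of $\mathcal W$ controls that of $L^\infty_{x'}L^2_{x''}$. So the projection of $g(t_*)$ to $\{|\xi'-Qn|\le1\}$ differs from $y_n(t_1)e^{iQn\cdot x'}G$ by a quantity tending to $0$ in $L^2_{x''}$, uniformly on $|x'|\le Q^2$. For large $Q$ this gives
\[
\|g(t_*)\|_{\dot H^s}^2\ge cQ^{4+2s}\sum|n|^{2s}|y_n(t_1)|^2,\qquad\|g(0)\|^2_{\dot H^s}\le CQ^{4+2s}\sum|n|^{2s}|y_n(0)|^2,
\]
where $c$ and $C$ depend only on $\chi$ and $s$. We conclude by \eqref{eq:CKSTT}.
\end{proof}

\begin{prop}[A growing profile]\label{prop:profile}
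Given $\delta,K>0$, there is $L\ge1$ such that for all large $N$ there are $T_*\in2\pi\mathbb N$ and $w=\Pi_\Omega w$ with
\[
T_*\le LN^{2\ee},\qquad\|w\|_{H^s}\le\delta/2,\qquad\|w\|_{H^1}\le LN^{-\ee},\qquad\|w\|_b\le L,
\]
\begin{equation}\label{eq:grown}
\|\Pi_{\{N/L\le|n|\le LN\}}\Psi_{T_*}w\|_{H^s}\ge K+2.
\end{equation}
\end{prop}

\begin{proof}
Tile $\RRR^4$ by equal boxes $\Box_n$ centered at the points $n/N$, $n\in\LLL$. For $g\in L^2(\RRR^4)$, let $T_Ng$ be the function on the torus with Fourier coefficients $|\Box_n|^{-1/2}\int_{\Box_n}\hat g$, where $\hat g$ is the unitary Fourier transform. Then $\|T_Ng\|_2\le\|g\|_2$ and $\|T_Ng\|_{H^1}\lesssim N\|g\|_{H^1}$. By \eqref{eq:thin} and density, $\|(1-\Pi_\Omega)T_Ng\|_2\to0$. We claim that for some $c_1>0$,
\begin{equation}\label{eq:consistency}
\Big\|\int_0^{2\pi}\NN_t(\Pi_\Omega T_Ng)\,dt-\mu c_1N^2T_N\RR(g)\Big\|_{(0)}=o(N^2),
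\end{equation}
uniformly for $g$ in compact subsets of $H^1$.

By Proposition \ref{prop:nonlinear}(1) and \eqref{eq:CRbound}, it suffices to prove this for one $g$ with $\hat g\in C_c^\infty$, and with $\Pi_\Omega$ removed. The subtracted terms in $\NN_t$ are then $O(1)$. With $f=T_Ng$, the $n$th Fourier coefficient of the rest of the integral is
\[
2\pi\mu\sum_{k,l\in\LLL,\ k\cdot l=0}\hat f(n+k)\overline{\hat f(n+k+l)}\hat f(n+l).
\]
Here $\hat f(n)=cN^{-2}(\hat g(n/N)+o(1))$, with support in $|n|\lesssim N$. The form $k\cdot l$ is a nondegenerate isotropic integral quadratic form in eight variables. By the circle method (\cite{HB}, and \cite{DKMV} for weights that do not vanish at the origin), there is $c'>0$ such that
\[
N^{-6}\sum_{k\cdot l=0}\varphi(k/N,l/N)\to c'\int\varphi(k,l)\,\delta_0(k\cdot l)\,dk\,dl,\qquad\varphi\in C_c^\infty(\RRR^8).
\]
These measures are positive, so the convergence is uniform over bounded equicontinuous families with a common compact support. Take $\varphi=\hat g(\xi+k)\overline{\hat g(\xi+k+l)}\hat g(\xi+l)$. The limit is then a positive multiple of $\widehat{\RR(g)}(\xi)$, and \eqref{eq:consistency} follows.

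Now take $g$ from Lemma \ref{lem:CR}, with $\|g(0)\|_{\dot H^s}<\delta/2$ and $\|g(t_*)\|_{\dot H^s}>K+2$. Put
\[
w_k=N^{-s}\Pi_\Omega T_Ng(c_1kN^{-2\ee}),\qquad0\le k\le k_*:=\lfloor t_*N^{2\ee}/c_1\rfloor.
\]
Then $\|w_k\|_{H^1}\lesssim N^{-\ee}$. Proposition \ref{prop:nonlinear}(1), \eqref{eq:consistency} and \eqref{eq:CR} give, in the norm $(0)$,
\[
\Psi_{2\pi}w_k=w_k-i\Pi_\Omega\int_0^{2\pi}\NN_t(w_k)\,dt+O(N^{-s-4\ee})=w_{k+1}+o(N^{-s-2\ee}).
\]
Since $\Psi_{2\pi k}=(\Psi_{2\pi})^k$, Lemma \ref{lem:stability} lets us add these errors. We get $\|\Psi_{2\pi k_*}w_0-w_{k_*}\|_{(0)}=o(N^{-s})$. The error is therefore $o(1)$ in $H^s$ on any annulus $N/L\le|n|\le LN$. On this annulus the $H^s$ norm of $w_{k_*}$ tends to the $L^2$ norm of $|\xi|^s\hat g(t_*)$ on $1/L\le|\xi|\le L$. Take $w=w_0$, $T_*=2\pi k_*$ and $L$ large. The bounds on $w$ hold because $\|w\|_{H^s}\le\|g(0)\|_{\dot H^s}+o(1)$, $\|w\|_2\lesssim N^{-s}$, and $w$ has frequencies $O(N)$.
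\end{proof}

\section{Modified flow maps}

We now work in the finite-dimensional space $\mathcal P=P_{\le R_\infty}L^2$, where $R_\infty>N_3$ will be chosen after $N$. No constant depends on $R_\infty$. All Hamiltonians and the algebras $\alg_{\ell'}$ are restricted to $\mathcal P$. Let
\[
h^{\rm dec}_t(f)=h_t(\Pi_\Omega f)+h_t\big((1-\Pi_\Omega)f\big).
\]
Fix a small $\tau$ with $2\pi/\tau\in\mathbb N$, independent of $N$, and put $t_j=j\tau$. Let $\Phi_j$ and $\Phi_j^{\rm dec}$ be the flow maps of $h_t$ and $h_t^{\rm dec}$ from $t_j$ to $t_{j+1}$. We consider two families of Hamiltonians, with $0\le\beta\le1$:
\[
\text{(I)}\quad H^\beta_t=\beta h_t,\qquad\qquad\text{(II)}\quad H_t^\beta=(1-\beta)h_t+\beta h_t^{\rm dec}.
\]
They conserve mass, so their flows are global. Let $\Phi^\beta$ be the flow map across $I=[t_j,t_{j+1}]$. It joins the identity to $\Phi_j$ in family (I), and $\Phi_j$ to $\Phi_j^{\rm dec}$ in family (II). By the standard variation formula for Hamiltonian flows, the vector field $X_\beta=\partial_\beta\Phi^\beta\circ(\Phi^\beta)^{-1}$ has the Hamiltonian
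\begin{equation}\label{eq:generator}
F_\beta(f)=\int_I(\partial_\beta H_t^\beta)(f(t))\,dt,
\end{equation}
where $f(t)$ is the trajectory of $H^\beta$ with $f(t_{j+1})=f$.

The next lemma is proved in Section 8. An operator on $\HH$ is applied to $f$ through the component of $f$ in $\HH$.

\begin{lem}[Motion of the high frequencies]\label{lem:high}
Let $K'>0$, and let $\tau$ be small depending on $K'$. In each family there are Hermitian operators $A_\beta(f)\in\alg_\ell$ and $A^0_\beta(f)\in\alg_{\ell_0}$, which are smooth functions of $(\beta,P_{\le N^{1/3}}f)$ and vanish in family (II), with the following properties. If $r\in\{s,\sigma\}$ and $\|f\|_{(r)}\le K'$, then for every envelope $\w$,
\begin{align}
\|A_\beta(f)-A^0_\beta(f)\|&\lesssim\ell_0^{-\nu},\label{eq:AA}\\
\|\Pi_S(X_\beta(f)+iA_\beta(f)f)\|_2&\lesssim\ell^{-\nu}N^{-s/2},\label{eq:XS}\\
\|P_R(X_\beta(f)+iA_\beta(f)f)\|_2&\lesssim(\ell^{-\nu}+R^{2-2r})\,\w_R\|f\|_\w.\label{eq:XR}
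\end{align}
The last bound holds for $R\ge N_0$ in family (I), and for $R>N_3$ in family (II).
\end{lem}

A first consequence is that trapped solutions have small tails.

\begin{lem}\label{lem:tails}
Let $(r,\w)$ be $(s,a)$ or $(\sigma,b)$. Suppose that $f_{j+1}=\Phi_jf_j$ and $\|f_j\|_{H^r}\le K+1$ for $0\le j\le j_*$, where $j_*=O(N^{2\ee})$ and $\tau$ is small depending on $K$. Then, for large $N$,
\[
\max_{j\le j_*}\|f_j\|_\w\le2(\|f_0\|_\w+K+1).
\]
\end{lem}

\begin{proof}
Let $R_*=N_2$ in the first case and $R_*=N_0$ in the second. For $R\le R_*$ we have $\|P_Rf_j\|_2\le(K+1)\w_R$. For $R>R_*$, the operator $A_\beta$ is Hermitian and commutes with $P_R$. So \eqref{eq:XR} for family (I) and Proposition \ref{prop:lwp} give
\[
\|P_Rf_{j+1}\|_2\le\|P_Rf_j\|_2+C(\ell^{-\nu}+R_*^{2-2r})\,\w_R\|f_j\|_\w.
\]
By \eqref{eq:ell}, \eqref{eq:front} and the definition of $N_2$, we have $j_*(\ell^{-\nu}+R_*^{2-2r})=o(1)$. Sum over $j$ and absorb the error.
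\end{proof}

Next we show that the energy of interaction between $\Omega$ and its complement is small compared with $\rho^2$.

\begin{lem}\label{lem:interaction}
In family (II), $|F_\beta(f)|=o(N^{-2\ee}\rho^2)$ uniformly on $\{\|f\|_b\le K'\}$, provided $\tau$ is small depending on $K'$.
\end{lem}

\begin{proof}
The trajectory in \eqref{eq:generator} satisfies $\|f\|_{Y,b}\lesssim1$. The difference $h_t-h_t^{\rm dec}$ is a sum of quadrilinear terms with at least one factor $\Pi_\Omega f$ and at least one factor $(1-\Pi_\Omega)f$. Split the factors into blocks $R_1\sim R_2\ge R_3\ge R_4$. Then $R_1>N_1$, and
\[
\sum_{R_1>N_1}b_{R_1}^2\log^2R_1\lesssim N^{-2s}\log^3N.
\]
By \eqref{eq:rho}, a contribution of size $o(N^{-2s-2\ee-12d})$ is acceptable. By \eqref{eq:ell}, this includes $O(\ell^{-\nu}N^{-2s}\log^4N)$.

\case{1}{$R_3\le N^{1/4}$.} One of the two high factors is supported in $\Omega$, where $\VV^\ell$ vanishes. By the symmetries of the quadrilinear form, Lemma \ref{lem:leak} applies with $q=P_{\le N^{1/4}}f$. It bounds the sum of these terms by $C\ell^{-\nu}\sum b_{R_1}^2$.

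\case{2}{$R_3>N^{1/4}$ and $R_4\le N_1$.} We have $R_3b_{R_3}\le R_4^{-\ee}$ and $R_4b_{R_4}\le1$. So \eqref{eq:quad} bounds each term by a constant times
\[
b_{R_1}^2\Big(R_4^{1-\ee}b_{R_4}(R_4/N_1)^\kappa+N^{-\kappa/4}\Big).
\]
Since $b_R\le R^{-s}\min(1,(N_0/R)^4)+N^{-s}$, the first summand in the bracket is at most
\[
N_0^{-2\ee}(N_0/N_1)^\kappa+N_1^{1-\ee}N^{-s}\lesssim N^{-2\ee-\kappa\eta/4}=N^{-2\ee-25d}.
\]
The sum over the blocks is acceptable.

\case{3}{$R_4>N_1$ and $R_1\le N_3$.} By \eqref{eq:thin}, the factor outside $\Omega$ has $L^\infty$ norm $O(N^{1.55-s})$. Placing the other three factors in $L^3$ bounds each term by $O(N^{1.6-4s})=O(N^{-2s-0.4})$. There are $O(\log^4N)$ terms.

\case{4}{$R_4>N_1$ and $R_1>N_3$.} By \eqref{eq:quad}, the sum is at most a constant times
\[
\sum_{R_1>N_3}a_{R_1}^2\sum_{N_1<R_3\le R_1}R_3^{-2\ee}\Big(\frac{R_3}{R_1}+\frac1{R_3}\Big)^\kappa\lesssim\rho^2(N_3^{-2\ee}+N_1^{-\kappa})=o(N^{-2\ee}\rho^2).\qedhere
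\]
\end{proof}

Lemma \ref{lem:fixed} requires maps that are controlled on all of $\mathcal P$. Write $f=x+z$, where $z=(\Pi_S+P_{>N_3})f$. We call a map of $\mathcal P$ \emph{tame} if, at every point, it sends the component $z$ to $Uz+\zeta$, where:
\begin{itemize}
\item $U\in\alg_\ell$ is unitary and lies within $O(\ell_0^{-\nu})$ of a unitary element of $\alg_{\ell_0}$;
\item $\|\Pi_S\zeta\|_2\lesssim\ell^{-\nu}N^{-s/2}$, and $\|P_R\zeta\|_2\lesssim(\ell^{-\nu}+N_3^{-2\ee})a_R$ for $R>N_3$.
\end{itemize}
Both $U$ and $\zeta$ may depend on the point, but the constants are uniform.

\begin{prop}\label{prop:maps}
Let $K_1>0$, and let $\tau$ be small depending on $K_1$. There are symplectic diffeomorphisms $\widetilde\Phi_j$ and $\Theta_j$ of $\mathcal P$ such that:
\begin{enumerate}
\item $\widetilde\Phi_jf=\Phi_jf$ if $\|f\|_a\le K_1$, and $\Theta_j\Phi_jf=\Phi_j^{\rm dec}f$ if $\|f\|_b\le K_1$;
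\item $\Theta_j$ has size $o(N^{-2\ee}\rho^2)$;
\item $\widetilde\Phi_j^{\pm1}$ and $\Theta_j^{\pm1}$ are tame.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\w=a$ in family (I) and $\w=b$ in family (II). These envelopes agree on the frequencies of $z$. Let $0\le\chi(x)\le1$ be smooth, equal to $1$ for $\|x\|_\w\le3K_1$ and supported in $\|x\|_\w\le4K_1$. Let $\theta(z)$ act separately on $\Pi_Sz$ and on each $P_Rz$, $R>N_3$, by smooth radial maps with $\|D\theta\|\lesssim1$. We take each of these maps to be the identity on a ball and to have values in the doubled ball. The radii are $3K_1\w_R$ for $B_R$ and $CK_1N^{-s/2}$ for $S$. For suitable $C$, we have $\theta(z)=z$ when $\|f\|_\w\le3K_1$. Moreover $\|x+\theta(z)\|_\w\le K'$ on the support of $\chi$, with $K'=O(K_1)$. Define
\[
\widetilde F_\beta(x+z)=\chi(x)\Big[F_\beta(x+\theta(z))+\tfrac12\langle A_\beta(x)z,z\rangle-\tfrac12\langle A_\beta(x)\theta(z),\theta(z)\rangle\Big].
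\]
Since $A_\beta(x+\theta(z))=A_\beta(x)$, the flow of this Hamiltonian satisfies
\[
i\frac{dz}{d\beta}=\chi(x)A_\beta z+\chi(x)\,D\theta(z)^{\mathsf T}\big[(\nabla_zF_\beta)(x+\theta(z))-A_\beta\theta(z)\big].
\]
The last term obeys the bounds required of $\zeta$, by \eqref{eq:XS} and \eqref{eq:XR} with $r=s$. The variable $x$ moves only within the compact support of $\chi$, and $\|z\|_2$ grows at most linearly. So the flow is complete. Let $\widetilde\Phi_j$ and $\Theta_j$ be its time-one maps in families (I) and (II).

Along a trajectory, let $U$ and $U^0$ be the unitary propagators of $\chi A_\beta$ and $\chi A_\beta^0$. They commute with $\Pi_S$ and the $P_R$, and $\|U-U^0\|\lesssim\ell_0^{-\nu}$ by \eqref{eq:AA}. Duhamel's formula, forward or backward, proves (3). In family (II) we have $A_\beta=0$, so (2) follows from Lemma \ref{lem:interaction}. Finally, if $\|f\|_\w\le K_1$, then $\|\Phi^\beta f\|_\w\le2K_1$ for all $\beta$, and $\widetilde F_\beta=F_\beta$ near this path. This proves (1).
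\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:two}]
The data trapped in both spaces form an open subset of $H^\sigma$. Suppose that it is not empty. Then it contains a trigonometric polynomial $p$. Let $\delta,K$ be trapping constants for $p$ in both spaces, and take $w,T_*,L$ from Proposition \ref{prop:profile}. With $\gamma_0$ from Lemma \ref{lem:reference}, put
\[
\gamma=N^{-\sigma/2}\ell^{-\nu/2}\gamma_0,\qquad p_*=p+\gamma+w,\qquad j_*=T_*/\tau.
\]
Since $\ell^{\nu/2}=\ell_0^{4D}$, we have $\|\gamma\|_{H^\sigma}=o(1)$. Define symplectic diffeomorphisms of $\mathcal P$ by
\[
J_jf=(1-\Pi_\Omega)f+\Psi_{t_j}\big(w+\Psi_{t_j}^{-1}\Pi_\Omega f\big).
\]
The map $\Phi_j^{\rm dec}$ is a product, and its factor on $\Pi_\Omega L^2$ is $\Psi_{t_{j+1}}\Psi_{t_j}^{-1}$. Hence
\begin{equation}\label{eq:intertwine}
J_0f=f+w,\qquad\Phi_j^{\rm dec}J_j=J_{j+1}\Phi_j^{\rm dec}.
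\end{equation}

\step{1}{Bounds for regular data.}
Call $\xi$ \emph{regular} if $\|\xi\|_2\le\rho$ and $\|P_R\xi\|_2\le a_R$ for all $R>N_3$. By \eqref{eq:rho}, this implies $\|\xi\|_b\le1$ and $\|\xi\|_{H^\sigma}=o(1)$. For regular $\xi,\xi'$, consider the data
\[
f_0=p+\gamma+w+\xi',\qquad v_0=p+\gamma+\xi.
\]
For large $N$ they lie within $\delta$ of $p$, in $H^s$ and in $H^\sigma$ respectively. So the solutions of the full equation are bounded by $K$ in these spaces.

For fixed $N$ these data are bounded in $\|\cdot\|_a$. By Proposition \ref{prop:lwp}, the solutions are then bounded in $H^5$ on $[0,T_*]$, with a bound depending on $N$. Since $H^3$ is an algebra, Gronwall's inequality shows that the solutions truncated to $\mathcal P$ approximate them in $H^3$ as $R_\infty\to\infty$, uniformly in the data and in $t\le T_*$. We fix $R_\infty$ so large that, for all regular $\xi,\xi'\in\mathcal P$, the orbits $f_{j+1}=\Phi_jf_j$ and $v_{j+1}=\Phi_jv_j$ satisfy
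\begin{equation}\label{eq:trapped}
\|f_j\|_{H^s}\le K+1,\qquad\|v_j\|_{H^\sigma}\le K+1\qquad(0\le j\le j_*).
\end{equation}
By \eqref{eq:front},
\begin{equation}\label{eq:vOmega}
\|\Pi_\Omega v_j\|_{H^1}\lesssim N_1^{1-\sigma}=o(N^{-\ee}).
\end{equation}
Lemma \ref{lem:tails} bounds $\|f_j\|_a$ and $\|v_j\|_b$, and Lemma \ref{lem:stability} then bounds $\|J_jv_j\|_b$. So for large $N$,
\begin{equation}\label{eq:K1}
\|f_j\|_a,\ \|v_j\|_b,\ \|J_jv_j\|_b\le K_1\qquad(0\le j\le j_*).
\end{equation}
Here $K_1$ depends on $p,K,L$, but not on $\tau$. We fix $\tau$ small enough for Lemma \ref{lem:tails} and for Proposition \ref{prop:maps} with this $K_1$. Then $j_*=O(N^{2\ee})$.

\step{2}{The comparison system.}
Set
\[
\Gamma_j=\big(J_{j+1}\Theta_j^{-1}J_{j+1}^{-1}\big)\Theta_j\widetilde\Phi_j,\qquad\Gamma=\Gamma_{j_*-1}\cdots\Gamma_0,\qquad\widetilde\Phi=\widetilde\Phi_{j_*-1}\cdots\widetilde\Phi_0.
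\]
For regular data, \eqref{eq:K1}, \eqref{eq:intertwine} and Proposition \ref{prop:maps}(1) give
\[
\Theta_j\widetilde\Phi_jJ_jv_j=\Phi_j^{\rm dec}J_jv_j=J_{j+1}\Phi_j^{\rm dec}v_j=J_{j+1}\Theta_jv_{j+1}.
\]
Therefore $\Gamma_jJ_jv_j=J_{j+1}v_{j+1}$, and
\begin{equation}\label{eq:endpoints}
\Gamma(p_*+\xi)=J_{j_*}v_{j_*},\qquad\widetilde\Phi(p_*+\xi')=f_{j_*}\qquad\text{for regular }\xi,\xi'.
\end{equation}
The map $\widetilde\Phi^{-1}\Gamma$ is a product of $2j_*$ symplectic conjugates of the maps $\Theta_j^{\pm1}$. So it has size $o(\rho^2)$. We conjugate it with the translation by $p_*$ and apply Lemma \ref{lem:fixed}. This gives $\xi\in\mathcal P$ with $\|\xi\|_2\le\rho$, and $\vartheta\in[1,2]$, such that
\begin{equation}\label{eq:fixed}
\widetilde\Phi^{-1}\Gamma(p_*+\xi)=p_*+e^{-i\vartheta}\xi.
\end{equation}

\step{3}{The point $\xi$ is regular.}
The maps $J_j$ do not change the component $z$. The other $4j_*$ factors of $\widetilde\Phi^{-1}\Gamma$ are tame. So at the point $p_*+\xi$, this map sends $z$ to $Uz+\zeta$, where $U\in\alg_\ell$ is unitary and, for some $U^0\in\alg_{\ell_0}$,
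\[
\|U-U^0\|\lesssim N^{2\ee}\ell_0^{-\nu}=o(1),\qquad\|\Pi_S\zeta\|_2\lesssim N^{2\ee}\ell^{-\nu}N^{-s/2},\qquad\sup_{R>N_3}\frac{\|P_R\zeta\|_2}{a_R}=o(1).
\]
The component $z$ of $p_*$ is $\gamma$. Projecting \eqref{eq:fixed} to $S$ gives $\|(U-1)\gamma\|_2\le2\rho+\|\Pi_S\zeta\|_2$. Hence, by \eqref{eq:ell},
\[
\|(U-1)\gamma_0\|_2\lesssim\rho N^{\sigma/2}\ell^{\nu/2}+N^{2\ee+d/2}\ell^{-\nu/2}=o(1).
\]
Now \eqref{eq:reference}, applied to $U-1$ and $U^0-1$, shows that $\|U-1\|=o(1)$. Projecting \eqref{eq:fixed} to a block with $R>N_3$ gives
\[
(e^{-i\vartheta}-U)P_R\xi=P_R\zeta.
\]
Since $|e^{-i\vartheta}-1|\ge0.9$, we obtain $\|P_R\xi\|_2\le2\|P_R\zeta\|_2\le a_R$ for large $N$.

\step{4}{The contradiction.}
Both $\xi$ and $\xi'=e^{-i\vartheta}\xi$ are regular. By \eqref{eq:endpoints} and \eqref{eq:fixed}, $f_{j_*}=J_{j_*}v_{j_*}$. By \eqref{eq:vOmega} and Lemma \ref{lem:stability},
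\[
\|\Pi_\Omega f_{j_*}-\Psi_{T_*}w\|_{(1)}=o(N^{-\ee}).
\]
On the annulus $N/L\le|n|\le LN$, this difference is $o(1)$ in $H^s$. So \eqref{eq:grown} gives $\|f_{j_*}\|_{H^s}\ge K+2-o(1)$, which contradicts \eqref{eq:trapped}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:focusing}]
Up to dilation there are countably many rational tori, and dilation is a symmetry of the problem. Choose one torus in each class. For each of these tori, each sign $\mu$ and each trigonometric polynomial with coefficients in $\mathbb Q+i\mathbb Q$, Theorem \ref{thm:two} allows at most one $s\in(1,s_0)$ for which the polynomial is trapped in $H^s$. Let $\mathcal E$ be the countable set of all these exponents.

Fix $s\in(1,s_0)\setminus\mathcal E$. Let $\mathcal U_K\subset H^s$ be the set of data whose solution has $H^s$ norm greater than $K$ at some time $t\ge0$ of its lifespan. It is open by local well-posedness. If it were not dense on a rational torus, its complement would contain an open set of trapped data, and hence one of the polynomials above. So it is dense. By Baire's theorem, as in \cite{Hani}, $\bigcap_{K\in\mathbb N}\mathcal U_K$ is a dense $G_\delta$ set. For global solutions, membership in this set is equivalent to \eqref{eq:unbounded}, by Remark \ref{rmk:persistence}.

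For general $\lambda$, identify all the tori with $\RRR^4/\ZZZ^4$ by a diagonal change of variables, so that $\lambda$ appears in the coefficients of the Laplacian. Let $(\mathcal O_i)$ be a countable base of nonempty open sets of $H^s$. Let $\Lambda_{i,K}$ be the set of $\lambda$ for which $\mathcal O_i\cap\mathcal U_K$ contains a smooth datum. It contains all rational tori, so it is dense. It is open, because a smooth datum gives a solution that stays smooth during its $H^s$ lifespan and depends continuously on $\lambda$ on compact time intervals. For $\lambda$ in the residual set $\bigcap_{i,K}\Lambda_{i,K}$, every $\mathcal U_K$ is dense, and we conclude as before. We take the intersection of the residual sets for the two signs.
\end{proof}

\section{Proof of Lemma \ref{lem:high}}

Fix a parameter value $\beta_0$ and a point $f$. Let $f^\beta(t)$ be the trajectory of $H^\beta$ with initial value $f_{\rm in}=(\Phi^{\beta_0})^{-1}f$ at $t_j$. Then
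\[
f^{\beta_0}(t_{j+1})=f,\qquad\partial_\beta f^\beta(t_{j+1})\big|_{\beta=\beta_0}=X_{\beta_0}(f).
\]
For a quantity $G$ depending on $\beta$ and any norm, write $\|G\|^*=\|G\|+\|\partial_\beta G\|$, evaluated at $\beta_0$. By the Leibniz rule, our multilinear estimates also hold for the starred norms. This includes \eqref{eq:Vsmall} and Lemma \ref{lem:leak}, after polarization in $q$. By Proposition \ref{prop:lwp}, $\|f^\beta\|^*_{Y,\w}\lesssim\|f\|_\w$ for every envelope.

\step{1}{The low frequencies.}
Put $P=P_{\le N^{1/3}}$. Let $m(\beta)=\beta$ in family (I) and $m(\beta)=1$ in family (II). Let $\varphi^\beta=P\varphi^\beta$ solve
\[
i\partial_t\varphi^\beta=m(\beta)P\NN_t(\varphi^\beta).
\]
Its initial value at $t_j$ is taken independent of $\beta$, and such that $\varphi^{\beta_0}(t_{j+1})=Pf$. Then $\|\varphi^\beta\|^*_{Y,(s)}\lesssim1$.

The function $Pf^\beta$ solves the same equation, up to cubic terms with a factor supported in blocks larger than $N^{1/3}$. Such a factor is $O(N^{-1/3})$ in $\|\cdot\|^*_{Y,(0)}$. We apply Proposition \ref{prop:nonlinear}(2) with $\w\equiv1$ to the difference $Pf^\beta-\varphi^\beta$. Integrating backward from $t_{j+1}$ at $\beta=\beta_0$ shows that the initial values differ by $O(N^{-1/3})$ in the norm $(0)$. Integrating forward from $t_j$ then gives $\|Pf^\beta-\varphi^\beta\|^*_{Y,(0)}\lesssim N^{-1/3}$. Hence $q=P_{\le N^{1/4}}\varphi^\beta$ satisfies
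\begin{equation}\label{eq:q}
\|P_{\le N^{1/4}}f^\beta-q\|^*_{Y,(1)}\lesssim N^{-1/12}.
\end{equation}

\step{2}{The rotations.}
Form the operators \eqref{eq:V} with this $q$. Let $U(t)\in\alg_\ell$ solve $i\partial_tU=m(\beta)\VV^\ell_tU$ with $U(t_j)=1$, and set
\[
A_{\beta_0}(f)=i\,\partial_\beta U(t_{j+1})\,U(t_{j+1})^{-1}\big|_{\beta=\beta_0}.
\]
Define $U^0$ and $A^0_{\beta_0}(f)$ in the same way from $\VV^{\ell_0}$. The propagators are unitary, so $A$ and $A^0$ are Hermitian. They are smooth functions of $(\beta_0,Pf)$. In family (II) the propagators do not depend on $\beta$, so $A=A^0=0$.

For small $\tau$, \eqref{eq:Vsmall} lets us absorb the linear term in Duhamel's formula. Thus $\|Ug\|_Y^*+\|U^0g\|^*_Y\lesssim\|g\|_2$ for $g\in\HH$, and in particular $\|A\|\lesssim1$. The last claim of Lemma \ref{lem:leak} then gives $\|(U-U^0)g\|_Y^*\lesssim\ell_0^{-\nu}\|g\|_2$. This proves \eqref{eq:AA}.

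\step{3}{The remainder.}
Let $Z$ be $S$, or a block $B_R$ in the range of \eqref{eq:XR}. Let $e_Z$ be the right side of \eqref{eq:XS} or \eqref{eq:XR}, respectively. We claim that
\begin{equation}\label{eq:remainder}
i\partial_t\Pi_Zf^\beta=m(\beta)\VV^\ell_t\Pi_Zf^\beta+G,\qquad\|G\|^*_{Y'}\lesssim e_Z.
\end{equation}
In family (I), the left side is $\beta\Pi_Z\NN_t(f^\beta)$. In family (II), $Z$ is disjoint from $\Omega$, and the left side is
\[
(1-\beta)\Pi_Z\NN_t(f^\beta)+\beta\Pi_Z\NN_t\big((1-\Pi_\Omega)f^\beta\big).
\]
There the projection $1-\Pi_\Omega$ changes neither $\Pi_Zf^\beta$ nor $P_{\le N^{1/4}}f^\beta$. So both cubic terms are handled by the following argument. Split each input at $N^{1/4}$ into a low and a high part. Three low inputs do not reach $Z$.

\case{1}{Exactly one input is high.} This input lies in boundedly many blocks, of the same size as the frequencies in $Z$. We replace the two low inputs by $q$, using \eqref{eq:q} and Proposition \ref{prop:nonlinear}(1) with $\w\equiv1$. Then we apply Lemma \ref{lem:leak}. Since $Z$ is a union of $\ell$-clusters, we obtain $\VV^\ell_t\Pi_Zf^\beta$ plus an error. The error is $O(\ell^{-\nu}\w_R\|f\|_\w)$ if $Z=B_R$, and $O(\ell^{-\nu}N^{-s/2})$ if $Z=S$.

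\case{2}{At least two inputs are high, and $Z=B_R$.} Proposition \ref{prop:nonlinear}(3) with $L=N^{1/4}$ gives the bound $O(e_Z)$, since $N^{-\kappa/4}\le\ell^{-\nu}$.

\case{3}{At least two inputs are high, and $Z=S$.} A test function $g=\Pi_Sg$ with $\|g\|_Y\le1$ satisfies $\|e^{it\Delta}g\|_{L^\infty}\le(\#S)^{1/2}\le N^{1/100}$. One input has frequency $\gtrsim N^{1/2}$, and another has frequency greater than $N^{1/4}$. Placing the three inputs in $L^3$ gives a constant times
\[
N^{1/100}\,(N^{1/2})^{1/100-s}\,(N^{1/4})^{1/100-s}\le N^{-s/2-1/5}\le e_Z.
\]

This proves \eqref{eq:remainder}. The function $y(t)=\Pi_Zf^\beta(t)-U(t)\Pi_Zf_{\rm in}$ solves $i\partial_ty=m(\beta)\VV^\ell_ty+G$ with $y(t_j)=0$. By \eqref{eq:Vsmall}, $\|y\|_Y^*\lesssim e_Z$. At $t=t_{j+1}$ and $\beta=\beta_0$ we have
\[
\Pi_ZX_{\beta_0}(f)=\partial_\beta U\,\Pi_Zf_{\rm in}+\partial_\beta y=-iA_{\beta_0}(f)(\Pi_Zf-y)+\partial_\beta y.
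\]
Since $A_{\beta_0}(f)$ is bounded and commutes with $\Pi_Z$, this gives \eqref{eq:XS} and \eqref{eq:XR}. \qed

\begin{thebibliography}{99}

\bibitem{B93} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I}, Geom. Funct. Anal. \textbf{3} (1993).

\bibitem{B99} J. Bourgain, \emph{On growth of Sobolev norms in linear Schr\"odinger equations with smooth time dependent potential}, J. Anal. Math. \textbf{77} (1999).

\bibitem{B00} J. Bourgain, \emph{Problems in Hamiltonian PDE's}, Geom. Funct. Anal., Special Volume, Part I (2000).

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. \textbf{182} (2015).

\bibitem{BGHS} T. Buckmaster, P. Germain, Z. Hani, and J. Shatah, \emph{Effective dynamics of the nonlinear Schr\"odinger equation on large domains}, Comm. Pure Appl. Math. \textbf{71} (2018).

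\bibitem{Chen} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. \textbf{181} (2010).

\bibitem{Deng} Y. Deng, \emph{On growth of Sobolev norms for energy critical NLS on irrational tori: small energy case}, Comm. Pure Appl. Math. \textbf{72} (2019).

\bibitem{DKMV} A. Dymov, S. Kuksin, A. Maiocchi, and S. Vl\u{a}du\c{t}, \emph{A refinement of Heath-Brown's theorem on quadratic forms}, arXiv:2110.13873.

\bibitem{EP} M. Entov and L. Polterovich, \emph{Lagrangian tetragons and instabilities in Hamiltonian dynamics}, Nonlinearity \textbf{30} (2017).

\bibitem{FGH} E. Faou, P. Germain, and Z. Hani, \emph{The weakly nonlinear large-box limit of the 2D cubic nonlinear Schr\"odinger equation}, J. Amer. Math. Soc. \textbf{29} (2016).

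\bibitem{Fos} D. Foschi, \emph{Maximizers for the Strichartz inequality}, J. Eur. Math. Soc. \textbf{9} (2007).

\bibitem{FGS} U. Frauenfelder, V. Ginzburg, and F. Schlenk, \emph{Energy capacity inequalities via an action selector}, Contemp. Math. \textbf{387} (2005); arXiv:math/0402404.

\bibitem{GG} P. G\'erard and S. Grellier, \emph{The cubic Szeg\H{o} equation and Hankel operators}, Ast\'erisque \textbf{389} (2017).

\bibitem{GHHMP} M. Guardia, Z. Hani, E. Haus, A. Maspero, and M. Procesi, \emph{Strong nonlinear instability and growth of Sobolev norms near quasiperiodic finite gap tori for the 2D cubic NLS equation}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem{GK} M. Guardia and V. Kaloshin, \emph{Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. \textbf{17} (2015).

\bibitem{Hani} Z. Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. \textbf{211} (2014).

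\bibitem{HPTV} Z. Hani, B. Pausader, N. Tzvetkov, and N. Visciglia, \emph{Modified scattering for the cubic Schr\"odinger equation on product spaces and applications}, Forum Math. Pi \textbf{3} (2015).

\bibitem{HB} D. R. Heath-Brown, \emph{A new form of the circle method, and its application to quadratic forms}, J. Reine Angew. Math. \textbf{481} (1996).

\bibitem{HTT3} S. Herr, D. Tataru, and N. Tzvetkov, \emph{Global well-posedness of the energy-critical nonlinear Schr\"odinger equation with small initial data in $H^1(\TTT^3)$}, Duke Math. J. \textbf{159} (2011).

\bibitem{HTT4} S. Herr, D. Tataru, and N. Tzvetkov, \emph{Strichartz estimates for partially periodic solutions to Schr\"odinger equations in $4d$ and applications}, J. Reine Angew. Math. \textbf{690} (2014).

\bibitem{Hofer} H. Hofer, \emph{On the topological properties of symplectic maps}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990).

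\bibitem{HZ} H. Hofer and E. Zehnder, \emph{Symplectic invariants and Hamiltonian dynamics}, Birkh\"auser, 1994.

\bibitem{IP} A. D. Ionescu and B. Pausader, \emph{The energy-critical defocusing NLS on $\TTT^3$}, Duke Math. J. \textbf{161} (2012).

\bibitem{KV} R. Killip and M. Vi\c{s}an, \emph{Scale invariant Strichartz estimates on tori and applications}, Math. Res. Lett. \textbf{23} (2016).

\bibitem{Kuk} S. B. Kuksin, \emph{Infinite-dimensional symplectic capacities and a squeezing theorem for Hamiltonian PDE's}, Comm. Math. Phys. \textbf{167} (1995).

\bibitem{Kwak} B. Kwak, \emph{Global well-posedness of the energy-critical nonlinear Schr\"odinger equations on $\TTT^d$}, arXiv:2411.18163.

\bibitem{RV} E. Ryckman and M. Vi\c{s}an, \emph{Global well-posedness and scattering for the defocusing energy-critical nonlinear Schr\"odinger equation in $\RRR^{1+4}$}, Amer. J. Math. \textbf{129} (2007).

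\bibitem{Vit} C. Viterbo, \emph{Symplectic topology as the geometry of generating functions}, Math. Ann. \textbf{292} (1992).

\bibitem{Yue} H. Yue, \emph{Global well-posedness of the energy-critical nonlinear Schr\"odinger equation on $\TTT^4$}, arXiv:1805.09816.

\bibitem{Zhu} X. Zhu, \emph{Polynomial upper bounds on Sobolev norms for the 4D energy-critical NLS on irrational tori: the small-energy case}, arXiv:2612.00977.

\end{thebibliography}

\end{document}
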